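\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\STSP}{\mathrm{STSP}}
\newcommand{\ATSP}{\mathrm{ATSP}}
\newcommand{\CONN}{\mathrm{CONN}}
\newcommand{\SPT}{\mathrm{SPT}}
\newcommand{\ARB}{\mathrm{ARB}}
\newcommand{\FORESTS}{\mathrm{FORESTS}}
\newcommand{\BRANCH}{\mathrm{BRANCH}}
\newcommand{\ORTH}{\mathrm{ORTH}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\title{Lower Bounds on the Number of Additional Variables\\ in Small Integer Programs}
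\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kaibel and Weltge proved that polynomial size integer programs for the traveling salesman problem need additional variables. We determine the exponent of the number that is needed. Every formulation with polynomially many inequalities for the tours on $n$ nodes has at least $n^{1-o(1)}$ additional variables, so the formulation of Miller, Tucker and Zemlin is optimal up to a factor $n^{o(1)}$. The additional variables may be continuous or unbounded integers, and the coefficients may be arbitrary real numbers. The same bound holds, and is tight in the same sense, for connected subgraphs, spanning trees, arborescences, forests and branchings. The proof combines a method for removing integer variables, whose cost does not depend on the coefficients, with an analysis of polyhedra that have few facets and contain many binary points.
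\end{abstract}

\section{Introduction}

There are two classical ways to write the traveling salesman problem on $n$ nodes as an integer program. The subtour elimination formulation has one variable per arc and exponentially many inequalities. The formulation of Miller, Tucker and Zemlin~\cite{MTZ} has only $O(n^2)$ inequalities, at the price of $n-1$ additional variables. Kaibel and Weltge~\cite{KW} showed that some price has to be paid: without additional variables, $2^{\Omega(n)}$ inequalities are necessary. They proved the same for several other sets defined by connectivity or acyclicity. The smallest number of inequalities in a formulation without additional variables, the \emph{relaxation complexity}, has since been studied in its own right~\cite{AS,AADH,AKW}.

An exponential relaxation complexity does not tell us how many additional variables are needed. The set of binary vectors with an even number of ones has exponential relaxation complexity, but it is described by the equation $\sum_i x_i=2y$ with one integer variable $y$. The lower bound of~\cite{KW} for tours is obtained by embedding precisely this set. It therefore leaves open whether a handful of well-chosen integer variables could replace all subtour elimination constraints. In this paper we show that almost linearly many are required.

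By a \emph{formulation} of a set $X\subseteq\{0,1\}^d$ we mean a description
\begin{equation}\label{eq:form}
X=\bigl\{x\in\{0,1\}^d:\ Ax+By\le b\ \text{ for some } y\in\Z^{k_1}\times\R^{k_2}\bigr\}
\end{equation}
with real $A$, $B$ and $b$. Its \emph{size} is the number of inequalities, and it has $k=k_1+k_2$ \emph{additional variables}. A vector $y$ as in~\eqref{eq:form} is a \emph{witness} for $x$. We impose no bound on the coefficients or on the witnesses.

As in~\cite{KW}, let $\STSP_n$, $\CONN_n$, $\SPT_n$ and $\FORESTS_n$ be the sets of characteristic vectors of hamiltonian cycles, connected spanning subgraphs, spanning trees and forests in the complete graph on $n$ nodes. Let $\ATSP_n$, $\ARB_n$ and $\BRANCH_n$ be those of hamiltonian cycles, spanning arborescences and branchings in the complete directed graph. Logarithms are to base two.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that the following holds for all $m\ge n\ge 20$ and each of these seven sets. If the set has a formulation of size at most $m$ with $k$ additional variables, then
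\[
k+1\ \ge\ n\cdot 2^{-C\sqrt{\log m\,\log\log m}}.
\]
\end{theorem}

For polynomial $m$, and more generally for $m=n^{o(\log n/\log\log n)}$, this gives $k\ge n^{1-o(1)}$. All seven sets have polynomial size formulations with $O(n\log n)$ additional variables, so the exponent $1$ is optimal.

Earlier methods apply to restricted kinds of formulations. If all additional variables are continuous, projecting them out leaves $m^{O(k)}$ inequalities, and~\cite{KW} gives $k+1=\Omega(n/\log m)$. If all variables are binary and all inequalities are clauses, the same follows from the bound of Paturi, Pudl\'ak and Zane~\cite{PPZ} for parity. A formulation with $k$ binary additional variables and general inequalities is an OR of $2^k$ ANDs of threshold gates. For constant depth circuits with a bottom layer of threshold gates, Williams recently proved lower bounds of the form $2^{n^{\Omega(1)}}$ for the inner product modulo two; see the account by Tomar~\cite{Tomar}. Through the embedding in Section~\ref{sec:lower}, they show that some small power of $n$ binary variables is needed. We use the same function. However, it has OR-AND-OR circuits of size $2^{O(\sqrt n)}$, so no bound on its total circuit size can force more than $O(\sqrt n)$ variables. Moreover, such circuits do not account for unbounded integer variables.

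A different line of work allows any number of continuous variables and counts all integer variables, including the original ones~\cite{CWZ,SSW}. For the traveling salesman problem it gives the bound $\Omega(n/\log n)$. This does not restrict formulations of type~\eqref{eq:form}, in which $\Theta(n^2)$ original variables are integral at no charge.

Our proof is based on completing parallelograms. For $S\subseteq\{0,1\}^d$ let
\[
S^+:=\{x_1+x_2-x_3:\ x_1,x_2,x_3\in S\}\cap\{0,1\}^d .
\]
Section~\ref{sec:basics} gives the upper bounds and introduces a set $X$ that does not contain $S^+$ for any large $S$. In Section~\ref{sec:remove} we show that a formulation of $X$ with few additional variables yields a large set $S$ and a polyhedron $P\supseteq S$ with few facets such that $S^+\cap P\subseteq X$. Section~\ref{sec:dense} is the main part of the paper. There we shrink $S$ until $S^+\subseteq P$, while keeping it large within a subcube. Theorem~\ref{thm:main} is derived in Section~\ref{sec:lower}, and Section~\ref{sec:open} lists some open questions.

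\section{Basic Observations}\label{sec:basics}

\subsection{Upper Bounds}

\begin{proposition}\label{prop:upper}
Each of the seven sets has a formulation of polynomial size with $O(n\log n)$ binary additional variables.
\end{proposition}
\begin{proof}
Any condition on $O(\log n)$ binary variables can be enforced by polynomially many inequalities, one per forbidden assignment. For hamiltonian cycles, give each node a position in $\Z/n\Z$, written in binary. Require that positions be distinct, and that an edge or arc be chosen if and only if its ends have consecutive positions.

For the other sets, give each node at most one parent, and a depth that exceeds the depth of its parent. An edge or arc is chosen if and only if it joins a parent to its child. For $\CONN_n$ we require only the ``if'' part. For $\CONN_n$, $\SPT_n$ and $\ARB_n$, no two nodes may both lack a parent. Each of these conditions concerns two nodes and hence $O(\log n)$ variables.
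\end{proof}

\subsection{Inner Products}

We will prove the lower bound first for
\[
\ORTH_q:=\bigl\{(u,v)\in\{0,1\}^q\times\{0,1\}^q:\ \ip uv \text{ is even}\bigr\}.
\]
This set contains at least half of all binary points. A \emph{subcube} is obtained by fixing all coordinates outside a set $V$ of \emph{free} coordinates, and we identify it with $\{0,1\}^V$. The \emph{density} of a set $S$ in a finite set $F$ is $|S\cap F|/|F|$. Let $\pi(V)$ be the number of indices $i$ for which $V$ contains both the coordinate $u_i$ and the coordinate $v_i$. The next lemma is a form of the standard rectangle bound for the inner product.

\begin{lemma}\label{lem:orth}
Let $S$ be a subset of density at least $2^{-K}$ of a subcube with free coordinates $V$. If $S^+\subseteq\ORTH_q$, then $\pi(V)\le 2K+4$.
\end{lemma}
\begin{proof}
Put $t=\pi(V)$ and fix the unpaired free coordinates so that the density does not drop. We may then regard $S$ as a set of entries of a $2^t\times 2^t$ matrix. The rows with fewer than $2^{t-K}/3$ elements of $S$ contain less than a third of $S$, and the same is true for columns. Hence there is $(u,v)\in S$ such that $U=\{u':(u',v)\in S\}$ and $W=\{v':(u,v')\in S\}$ both have at least $2^{t-K}/3$ elements.

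Since $(u',v')=(u',v)+(u,v')-(u,v)$, we have $U\times W\subseteq S^+$. So the parity of $\ip{u'}{v'}$ is constant on $U\times W$, and $U-u$ is orthogonal to $W-v$ in $\F_2^t$. Thus $2^{2t-2K}/9\le|U||W|\le 2^t$.
\end{proof}

\section{Removing the Additional Variables}\label{sec:remove}

Binary additional variables can be removed by enumerating their values. This section provides a substitute that works for all formulations.

\begin{theorem}\label{thm:remove}
Let $d\ge2$, and let $X\subseteq\{0,1\}^d$ have a formulation of size $m\ge1$ with $k\ge1$ additional variables. Then $X$ is a union of $2^{O(k\log^2(dkm))}$ sets $S$, each contained in a polyhedron $P$ that is defined by at most $m+2k$ inequalities and satisfies $S^+\cap P\subseteq X$.
\end{theorem}

If three witnesses have nearly the same slack in every inequality, then $y_1+y_2-y_3$ is a witness for $x_1+x_2-x_3$. We would therefore like to sort witnesses by their approximate slacks. There are two obstacles. The number of inequalities is too large, and the slacks of unbounded witnesses can have too many orders of magnitude. We begin with the second.

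\subsection{Orders of Magnitude}

\begin{lemma}\label{lem:scales}
Let $f\colon\R^D\to\R$ be affine, $U\ge2$ and $0<\gamma\le1$. The integer points of $[-U,U]^D$ can be divided into classes, polynomially many in $D$, $\log U$ and $1/\gamma$, such that $|f(z)-f(z')|\le\gamma|f(z'')|$ for all $z,z',z''$ in the same class.
\end{lemma}
\begin{proof}
By Cramer's rule, any $D+2$ of these points satisfy a nontrivial affine dependency with integer coefficients of absolute value at most $G=(D+1)!\,U^{D+1}$. Their $f$-values satisfy the same dependency. Put $H=(D+1)G$. It follows that $|f|$ cannot take $D+2$ nonzero values of which each exceeds $H$ times the next. So the nonzero values of $|f|$ lie in $D+1$ intervals of the form $[t/H,t]$. Cut these into intervals of ratio at most $1+\gamma$, and classify points by the interval and the sign of $f$. The zeros of $f$ form one more class.
\end{proof}

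\subsection{Formulations with Few Inequalities}

We use the flatness theorem in the version of Kannan and Lov\'asz~\cite{KL}: if a compact convex set in $\R^e$ contains no integer point, then some nonzero integral linear form varies by at most $O(e^2)$ on it. Recursion along such forms is standard in parametric integer programming~\cite{Kannan}. Here we need that, on average, each level of the recursion costs only polylogarithmically many bits.

\begin{proposition}\label{prop:fewrows}
Let $d\ge 2$, and let $X\subseteq\{0,1\}^d$ have a formulation~\eqref{eq:form} of size $m$ in which all additional variables are integer and $By\le0$ implies $y=0$ for real $y$. Then $X$ is a union of $2^{O(m\log^2(dm))}$ sets $S$ with $S^+\subseteq X$.
\end{proposition}
\begin{proof}
The matrix $B$ is injective, so $\Gamma=B\Z^k$ is a lattice in $\im B$. A binary point $x$ lies in $X$ if and only if $b-Ax+\Gamma$ contains a nonnegative vector. All sets $\{y:By\le b'\}$ are bounded, so we may increase $b$ slightly without changing $X$. Thus we can fix a strictly positive vector $s(x)\in b-Ax+\Gamma$ for every $x\in X$. Inequalities, minima and absolute values of vectors are taken coordinatewise.

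We split $X$ into classes in at most $m$ stages. A class $S$ at stage $\ell$ comes with a matrix $E\in\R^{\ell\times m}$, a set $J$ of $\ell$ columns such that $E_J$ is invertible, and two maps on $S$. The first is $\tilde s\colon S\to\R^m$. The second assigns to $x$ an integer vector $z(x)$ that consists of $x$ and at most $\ell$ further entries. For a set $I$ of $\ell$ columns put $\nu_x(I)=|\det E_I|\prod_{i\in I}s_i(x)$. We maintain the following properties.
\begin{enumerate}
\item[(a)] $E\tilde s$ is constant on $S$, and $s-\tilde s$ is an affine function of $z$.
\item[(b)] $|s(x)-\tilde s(x)|\le\frac{\ell}{4m}\,s(x')$ for all $x,x'\in S$.
\item[(c)] $\nu_x(I)\le2\nu_x(J)$ for all $x\in S$ and all $I$ obtained from $J$ by exchanging one element.
\item[(d)] Either $\ker E\supsetneq\im B$, or $\ker E$ is spanned by vectors of $\Gamma$.
\end{enumerate}
Initially $S=X$, $\ell=0$, $\tilde s=s$ and $z(x)=x$.

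\medskip\noindent\emph{Finding a new equation.}
We show that either $S^+\subseteq X$, in which case $S$ is final, or there is a vector $c$, not orthogonal to $\ker E$, such that $\ip c{\tilde s}$ is an affine function of $z$ after appending at most one entry to $z$. If $\ker E\supsetneq\im B$, take $c$ orthogonal to $\im B$ but not to $\ker E$. Then $\ip c{s(x)}=\ip c{b-Ax}$, and the claim follows from (a).

Otherwise $\Gamma'=\Gamma\cap\ker E$ spans $\ker E$. Let $H$ be the translate of $\ker E$ that contains $\tilde s(S)$, and put
\[
\eta=\tfrac14\min_{x\in S}s(x),\qquad Q=\{t\in H:\ t\ge3\eta\}.
\]
The set $Q$ is compact, and it contains $\tilde s(S)$ by (b). Suppose that $Q$ meets $t+\Gamma'$ for every $t\in H$, as it does when $\ell=m$. Given $x=x_1+x_2-x_3\in S^+$, choose $g\in\Gamma'$ with $\tilde s(x_1)+\tilde s(x_2)-\tilde s(x_3)+g\ge3\eta$. By (b), the vector $s(x_1)+s(x_2)-s(x_3)+g\in b-Ax+\Gamma$ is nonnegative. Hence $S^+\subseteq X$.

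If $Q$ misses some $t+\Gamma'$, the flatness theorem gives a nonzero linear form on $\ker E$ that is integral on $\Gamma'$ and varies by at most $\omega=O(m^2)$ on $Q$. As $\Gamma'$ is a direct summand of $\Gamma$, this form extends to a form $\ip c\cdot$ on $\R^m$ that is integral on $\Gamma$. By (a), $\ip c{\tilde s(x)}$ is an affine function of $z(x)$ plus an integer. We may take the linear coefficients of this function in $[0,1)$, and its constant term within $1$ of a value of $\ip c\cdot$ on $Q$. The integer then has absolute value at most $\|z(x)\|_1+\omega+1$, and we append it to $z(x)$. Consequently $\|z\|_1\le2^m(d+\omega+1)$ at all stages.

\medskip\noindent\emph{Splitting the class.}
Subtract a combination of the rows of $E$ from $c$ to obtain a vector $\bar c\neq0$ that vanishes on $J$. The function $f=\ip{\bar c}{\tilde s}$ is still affine in $z$. Split $S$ according to an index $j$ maximizing $|\bar c_j|s_j(x)$, and according to the classes of Lemma~\ref{lem:scales} for $f$ with $\gamma=1/(16m^2)$.

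Consider one new class, and let $f_0$ be a value of $f$ on it. Let $w$ be the vector supported on $J\cup\{j\}$ with $Ew=0$ and $\ip{\bar c}w=1$. For every $x'$ in the class, (c) with Cramer's rule and (b) give, respectively,
\[
|w|\le\frac{2\,s(x')}{|\bar c_j|\,s_j(x')}\qquad\text{and}\qquad |f(x')|\le2m\,|\bar c_j|\,s_j(x').
\]
Hence $|f(x)-f_0|\,|w|\le 4m\gamma\,s(x')=s(x')/(4m)$ for all $x,x'$ in the class. Replace $\tilde s$ by $\tilde s-(f-f_0)w$, append the row $\bar c$ to $E$, and add $j$ to $J$. Now (a), (b) and (d) hold for stage $\ell+1$. To restore (c), perform for each $x$ exchanges that more than double $\nu_x(J)$ until none is left. Split the class according to the sequence of exchanges.

\medskip\noindent\emph{Counting the classes.}
Fix $x$ and consider the ratio $\sum_I\nu_x(I)^2/\nu_x(J)^2$. It starts at $1$ and is never smaller. By the Cauchy--Binet formula, its numerator is the Gram determinant of the rows of $E\operatorname{diag}(s(x))$. Appending $\bar c$ multiplies the numerator by at most $\sum_i\bar c_i^{\,2}s_i(x)^2$ and the denominator by $\bar c_j^{\,2}s_j(x)^2$. So the ratio grows by a factor of at most $m$ per stage. Every exchange divides it by more than $4$, and thus $x$ undergoes at most $m\log m$ exchanges in total. The final class of $x$ is determined by $O(\log m)$ bits per exchange and $O(\log(dm))$ further bits per stage.
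\end{proof}

\subsection{General Formulations}

To reduce the number of inequalities we use vertical decomposition, a familiar tool in point location; see, e.g.,~\cite{ES}.

\begin{proof}[Proof of Theorem~\ref{thm:remove}]
Fix a witness for every $x\in X$, and add $2k$ inequalities $-M\le y_j\le M$ that all these witnesses satisfy. For a given $x\in X$, eliminate the additional variables one by one, starting with the continuous ones.

To eliminate $y_j$, write the current inequalities that contain $y_j$ as lower and upper bounds on it. Let $f$ be the largest lower bound and $g$ the smallest upper bound at $x$ and its witness. Replace these inequalities by $f\le g$, by $f'\le f$ for each other lower bound $f'$, and by $g\le g'$ for each other upper bound $g'$. If $y_j$ is an integer variable, also set aside the two inequalities $f\le y_j\le g$. The current system does not grow, and it remains satisfied by $x$ and its witness. Any of its solutions, together with any $y_j\in[f,g]$, solves the previous system.

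In the end the current system defines a polyhedron $P\subseteq\R^d$. The at most $2k$ inequalities set aside are a formulation of some set $X'\subseteq\{0,1\}^d$, and $x\in X'\cap P\subseteq X$. There are at most $(m+2k)^{2k}$ possible pairs $(P,X')$. The formulation of $X'$ is triangular and has only integer variables, so Proposition~\ref{prop:fewrows} applies. (If there are no integer variables, then $X'=\{0,1\}^d$ and the conclusion is trivial.) It writes $X'$ as a union of sets $S'$ with $(S')^+\subseteq X'$. The sets $S=S'\cap P$ are as required.
\end{proof}

\section{Polyhedra with Many Binary Points}\label{sec:dense}

In this section we extend Lemma~\ref{lem:orth} to the situation produced by Theorem~\ref{thm:remove}.

\begin{theorem}\label{thm:dense}
Let $d=2q$ and $m\ge\max\{d,4\}$, and let $P\subseteq\R^d$ be defined by at most $m$ inequalities. Let $S\subseteq P\cap\{0,1\}^d$ satisfy $|S|\ge2^{d-\kappa}$ for a positive integer $\kappa$. If $S^+\cap P\subseteq\ORTH_q$, then $\kappa\ge q\cdot2^{-O(\sqrt{\log m\log\log m})}$.
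\end{theorem}

We may assume that $m$ exceeds a suitable constant. Put $L=\lceil\log m\rceil$, and write $\tO(t)$ for a quantity bounded by $L^{O(1)}t$. Only the binary points of $P$ matter. On these, every inequality is equivalent to one of the form $\ell(x)\ge0$, where $\ell$ is affine with integer coefficients of encoding length polynomial in $d$~\cite[Sect.~2.2]{KW}. Replacing $\ell$ by $2\ell+1$, we may assume that $P$ is given by such functions and that each of them is at least $1$ on $S$.

The proof proceeds in rounds. Each round shrinks $S$ and makes all but a fraction $2^{-\lambda}$ of the remaining inequalities valid for $S^+$. We measure the size of $S$ by two parameters.

\begin{definition}
Let $\kappa,K$ be positive integers. A \emph{$(\kappa,K)$-piece} with free coordinates $V$ is a pair of subsets $S\subseteq A$ of a subcube $\{0,1\}^V$ such that $A$ is cut out of the subcube by at most $K$ halfspaces, and $S$ has density at least $2^{-\kappa}$ in $A$ and at least $2^{-K}$ in the subcube.
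\end{definition}

A round will increase $\kappa$ by a constant and replace $K$ by $\tO(K+4^\lambda\kappa)$. The large factor $4^\lambda$ multiplies only $\kappa$, so it does not compound over the rounds. This is what leads to the exponent $1-o(1)$.

\subsection{Boxes}

Let $N=C_0L$, where $C_0$ is a sufficiently large integer constant. Given a partition $V=V_1\cup\dots\cup V_N$, a \emph{box} is a product $B=B_1\times\dots\times B_N$ of nonempty sets $B_g\subseteq\{0,1\}^{V_g}$. We first pass to a box in which no halfspace distinguishes $S$ from the whole box.

\begin{lemma}\label{lem:box}
Let $(S,A)$ be a $(\kappa,K)$-piece with free coordinates $V$, and let $2^{-O(L)}\le\varepsilon\le1$. There is an integer $K_1=\tO(K+\kappa/\varepsilon)$ with the following property. For every partition with $|V_g|\ge K_1$ for all $g$, there is a box $B$ such that $(S\cap B,B)$ is a $(\kappa+1,K_1)$-piece, and the densities of any halfspace in $B$ and in $S\cap B$ differ by at most $\varepsilon$.
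\end{lemma}
\begin{proof}
Put $t=\lceil300N/\varepsilon\rceil$. A box whose factors have at least $Nt$ elements can be \emph{split} along a halfspace $H$ as follows. Without changing the binary points of $H$, perturb it so that its normal $a$ takes distinct values on them. Sort each $B_g$ by the contribution to $\ip ax$, and divide it into $t$ consecutive parts whose sizes differ by at most one. This gives $t^N$ subboxes. Each is cut out by $2N$ further halfspaces, and its relative size lies between $(2t)^{-N}$ and $3t^{-N}$.

Say that $H$ \emph{cuts} a box if the box has points both inside and outside $H$. Index the subboxes by $\{1,\dots,t\}^N$. On each of the at most $Nt^{N-1}$ lines in direction $(1,\dots,1)$, at most one subbox is cut. So the cut subboxes have total relative size at most $3N/t\le\varepsilon/100$.

Start with the whole subcube. As long as a box is cut by one of the halfspaces defining $A$, split it along such a halfspace, up to depth $3K$. If a point ends in a box that is still cut, then in more than $2K$ splits it fell into a subbox cut by the halfspace just used. For a uniformly random point this has probability at most $2^{3K}100^{-2K}\le2^{-K-1}$. Hence at least half of $S$ lies in final boxes contained in $A$. These boxes are disjoint, so $S$ has density at least $2^{-\kappa-1}$ in one of them, say $B$.

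Now suppose that a halfspace $H$ has density $\alpha$ in $B$ and density more than $\alpha+\varepsilon$ in $S\cap B$. Split $B$ along $H$. The subboxes that meet $H$ have total relative size at most $\alpha+\varepsilon/2$. In one of them the density of $S$ is therefore larger by a factor of at least $1+\varepsilon/2$, and we continue with that subbox. This happens at most $2(\kappa+1)/\varepsilon$ times. On binary points, complements of halfspaces are halfspaces, so the last box satisfies the two-sided estimate.

The last box results from at most $r=3K+2(\kappa+1)/\varepsilon$ splits. Take $K_1=\lceil N(r+2)\log(2t)\rceil+\kappa+1$. Then all factors have at least $2^{K_1}(2t)^{-r}\ge Nt$ elements throughout, and the result is a $(\kappa+1,K_1)$-piece.
\end{proof}

\subsection{Linear Forms That Vary Little on a Box}

For a matrix $M$, let $M_j$ be its $j$-th column and $M_W$ the submatrix with column set $W$. We use the following smoothed version of the rank:
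\[
\rho(M)=\tr\bigl(MM^T(I+MM^T)^{-1}\bigr)=\rho(M^T).
\]
It is at most the number of rows. Put $\sigma_j(W)=M_j^T(I+M_{W\setminus j}M_{W\setminus j}^T)^{-1}M_j$. The Sherman--Morrison formula gives
\begin{equation}\label{eq:rho}
\rho(M_W)=\sum_{j\in W}\frac{\sigma_j(W)}{1+\sigma_j(W)},\qquad
0\le\rho(M_W)-\rho(M_{W\setminus j})\le\frac{\sigma_j(W)}{1+\sigma_j(W)}\quad(j\in W).
\end{equation}
In particular, adding a column or a row increases $\rho$ by at most one.

We need two known inequalities. The first~\cite[Cor.~2.4]{RV} states that $\Pr[\|G\xi-y\|_2<\|G\|_F/2]\le2\exp(-c\|G\|_F^2/\|G\|^2)$ for a uniformly random sign vector $\xi$, every nonzero matrix $G$ and every $y$, where $c>0$ is a constant. Applied to $G=(I+MM^T)^{-1/2}M$, it shows that
\begin{equation}\label{eq:smallball}
\rho(M)=O\bigl(R^2+\log(2/\delta)\bigr)
\end{equation}
whenever $M$ maps a fraction $\delta$ of all binary points into a Euclidean ball of radius $R$.

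The second inequality~\cite{BLM} concerns a function $Y\ge0$ of independent random variables. Suppose that for each $j$ there is a function $Y_j$, not depending on the $j$-th variable, such that $0\le Y-Y_j\le1$ and $\sum_j(Y-Y_j)\le Y$. Then
\begin{equation}\label{eq:blm}
\Pr[Y\le\Ex Y-t]\le\exp\bigl(-t^2/(2\Ex Y)\bigr)\qquad(t>0).
\end{equation}

Let $\theta>0$ be a sufficiently small constant, chosen before $C_0$. Call $v\in\R^V$ \emph{steady} on a box $B$ if
\[
\frac1N\sum_{g=1}^N\Pr\bigl[\,|\ip{v_{V_g}}{x_g-x_g'}|>\theta\,\bigr]\le\theta ,
\]
where $x_g,x_g'$ are independent and uniform in $B_g$. The next lemma says that, modulo a few small integer vectors, all steady vectors are sparse plus short. Its proof uses dissociated sets as in inverse Littlewood--Offord theory~\cite{TV}, and a leave-one-out argument as in the analysis of uniform matrix sampling~\cite{CLMMPS}.

\begin{lemma}\label{lem:steady}
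Let $\mathcal A\subseteq\R^V$ be a set of $m^{O(1)}$ vectors, and let $K_1$ be a positive integer with $|V|\ge N^2K_1$. There is a partition of $V$ into $N$ parts of size at least $K_1$ with the following property. For every box $B$ with $|B|\ge2^{|V|-K_1}$ there is a set $\mathcal G$ of $\tO(K_1)$ vectors in $\{-d^2,\dots,d^2\}^V$ such that every $v\in\mathcal A$ that is steady on $B$ can be written as
\begin{equation}\label{eq:decomp}
v=w+u+e,\qquad w\in\operatorname{span}\mathcal G,\quad|\operatorname{supp}u|\le200N,\quad\|e\|_2\le16\sqrt N .
\end{equation}
\end{lemma}
\begin{proof}
Put $r=\lceil K_1/\theta\rceil\le d$. A set of columns is \emph{dissociated} if every nontrivial combination of them with coefficients in $\{-1,0,1\}$ has maximum norm greater than $1$. Let $W_p$ be a random subset of $V$ that contains each element independently with probability $p$.

\medskip\noindent\emph{Step 1: the partition.}
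We claim that there is a partition with parts of size at least $K_1$ such that every matrix $M$ with at most $r$ rows, all taken from $\mathcal A$, satisfies:
\begin{enumerate}
\item[(i)] $\Ex\rho(M_{W_{1/N}})\le\frac1N\sum_g\rho(M_{V_g})+r/20$;
\item[(ii)] if $M$ has a dissociated set of $N^2r$ columns, then every $M_{V_g}$ has one of more than $r$ columns.
\end{enumerate}
Assign the elements of $V$ to the parts independently and uniformly. For fixed $M$ let $Y=\sum_g\rho(M_{V_g})\le Nr$, and let $Y_j$ be the same sum with column $j$ deleted. By~\eqref{eq:rho} we may apply~\eqref{eq:blm}, so (i) fails with probability at most $\exp(-Nr/800)$. By Chernoff's bound, (ii) fails with probability at most $N\exp(-Nr/8)$, and some part is too small with probability at most $N\exp(-N/8)$. There are $2^{O(Lr)}$ matrices, so the claim follows if $C_0$ is large.

Fix such a partition and a box $B$ as in the statement. From now on, the rows of all matrices are steady vectors from $\mathcal A$.

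\medskip\noindent\emph{Step 2: small rank on random columns.}
Let $M$ have $t\le r$ rows. Say that a row $v$ \emph{fails} at $(x_g,x_g')$ if $|\ip{v_{V_g}}{x_g-x_g'}|>\theta$. For all but $\sqrt\theta N$ indices $g$, the expected number of failing rows is at most $\sqrt\theta\,t$. For such a $g$ we can fix $x'_g$ so that at most $2\sqrt\theta\,t$ rows fail for at least half of all $x_g\in B_g$. Among these $x_g$, take the most frequent set of failing rows, and delete these rows from $M$. Let $M'$ be the remaining matrix.

The set $B_g$ has density at least $2^{-K_1}$ in $\{0,1\}^{V_g}$. Hence $M'_{V_g}$ maps a fraction of at least $2^{-\beta r}$ of all binary points into a ball of radius $\theta$ in the maximum norm. Here $\beta=2\theta+h_2(2\sqrt\theta)$, where $h_2$ is the binary entropy function. By~\eqref{eq:smallball},
\[
\rho(M_{V_g})\le\rho(M'_{V_g})+2\sqrt\theta\,r=O\bigl((\sqrt\theta+\beta)\,r\bigr).
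\]
For the other $g$ we have $\rho(M_{V_g})\le r$. If $\theta$ is small, the average over all $g$ is at most $r/20$. By (i) and monotonicity,
\begin{equation}\label{eq:smallrank}
\Ex\rho(M_{W_p})\le r/10\qquad\text{for all }p\le1/N.
\end{equation}

\medskip\noindent\emph{Step 3: rounding $r$ rows.}
With $M'$ and $g$ as above, $M'_{V_g}$ has no dissociated set of more than $r$ columns. Indeed, two binary points that differ only on a dissociated set cannot both be mapped into the ball, and $\beta\le1$. By (ii), a maximal dissociated set $D$ of columns of $M'$ has fewer than $N^2r$ elements. By maximality, $M'=M'_DT+T'$, where $T$ has entries in $\{-1,0,1\}$ and $T'$ has entries in $[-1,1]$. Collect the rows of $T$, and the rows of $d^2T'$ rounded to integers. Every row of $M'$ is within $d^{-2}$ of their span in the maximum norm.

The matrix $M'$ contains at least half of the rows of $M$, and we repeat the argument with the deleted rows. This gives a set $\mathcal G_M$ of $\tO(r)$ vectors in $\{-d^2,\dots,d^2\}^V$ such that
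\begin{equation}\label{eq:round}
M^T\mu\text{ has Euclidean distance at most $1$ from }\operatorname{span}\mathcal G_M\quad\text{whenever }\|\mu\|_2\le1 .
\end{equation}

\medskip\noindent\emph{Step 4: from $r$ rows to all rows.}
Let $\mathcal F$ be any nonempty set of steady vectors from $\mathcal A$. It suffices to find a set $\mathcal G$ that works for half of $\mathcal F$, since $O(L)$ repetitions then deal with all steady vectors. Draw $v$ and the $r-1$ rows of a matrix $M$ independently and uniformly from $\mathcal F$. For $W\subseteq V$ put
\[
f(W)=\min_\mu\Bigl(\|\mu\|_2^2+\|(v-M^T\mu)_W\|_2^2\Bigr)=v_W^T(I+M_W^TM_W)^{-1}v_W,
\qquad\varphi=\frac f{1+f}.
\]
Both functions are nondecreasing in $W$. Append the row $v$ to $M$, restrict to the columns in $W$, and apply the identity in~\eqref{eq:rho} to the transpose. The term belonging to $v$ is $\varphi(W)$. The $r$ rows are exchangeable, so~\eqref{eq:smallrank} gives $\Ex\varphi(W_p)\le1/10$ for $p\le1/N$.

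The derivative of $\Ex\varphi(W_p)$ with respect to $p$ is $\sum_j\Ex[\varphi(W_p\cup j)-\varphi(W_p\setminus j)]$. By the mean value theorem there is $p\in[\frac1{2N},\frac1N]$ such that, with $W=W_p$,
\[
\Delta:=\sum_{j\notin W}\bigl(\varphi(W\cup j)-\varphi(W)\bigr)\qquad\text{satisfies}\qquad\Ex\Delta\le2N .
\]
Let $Z=\{j\notin W:\sigma_j(W)>1\}$. This set does not depend on $v$. Since $\sigma_j(W)$ is independent of the event $j\in W$, we get $r\ge\Ex\rho(M_W)\ge p\,\Ex|Z|/2$ from~\eqref{eq:rho}. So $\Ex|Z|\le4Nr$. By Markov's inequality, the events
\[
f(W)\le1,\qquad\Delta\le20N,\qquad|Z|\le40Nr
\]
hold together with probability at least $3/5$. Fix $M$ and $W$ such that they hold for at least half of all $v\in\mathcal F$. Let $\mathcal G$ consist of $\mathcal G_M$ and the unit vectors indexed by $Z$.

Take such a $v$, let $\mu$ attain $f(W)$, and put $y=v-M^T\mu$. Then $\|\mu\|_2\le1$ and $\|y_W\|_2\le1$. For $j\notin W$, minimizing the quadratic function with one more term gives
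\[
f(W\cup j)=f(W)+\frac{y_j^2}{1+\sigma_j(W)}.
\]
For $j\notin W\cup Z$ this implies $\varphi(W\cup j)-\varphi(W)\ge\min\{y_j^2,1\}/10$. Therefore $\sum_{j\notin W\cup Z}\min\{y_j^2,1\}\le200N$. Let $u$ consist of those entries of $y$ outside $Z$ whose absolute value exceeds $1$. There are at most $200N$ of them, and the other entries outside $Z$ have squared norm at most $200N+1$. Together with~\eqref{eq:round}, this yields~\eqref{eq:decomp}.
\end{proof}

\subsection{One Round}

\begin{lemma}\label{lem:round}
There is an integer constant $C$ with the following property. Let $(S,A)$ be a $(\kappa,K)$-piece with free coordinates $V$ and $S\subseteq P$. Let $\mathcal L$ be a subset of the functions defining $P$, and let $\lambda\in\{1,\dots,L\}$. Put $K'=L^C(K+4^\lambda\kappa)$ and suppose that $\pi(V)\ge L^C4^\lambda K'$. Then there is a $(\kappa+6,K')$-piece $(S',A')$ with free coordinates $V'$ such that $S'\subseteq S$, $\pi(V')\ge\pi(V)/L^C$, and all but at most $2^{-\lambda}|\mathcal L|$ functions in $\mathcal L$ are nonnegative on $(S')^+$.
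\end{lemma}
\begin{proof}
Put $h=\lambda+5$ and $\varepsilon=4^{-h}/N$, and let $K_1=\tO(K+4^\lambda\kappa)$ be given by Lemma~\ref{lem:box}. For $\ell\in\mathcal L$ let $a_\ell\in\R^V$ be its linear part on the subcube. Let $\mathcal A$ consist of the vectors $\theta a_\ell/\tau$, where $\tau$ runs through $1,2,4,\dots$ up to the first value that is at least $\|a_\ell\|_1$. By the bound on the encoding lengths, $|\mathcal A|=m^{O(1)}$. Choose first a partition by Lemma~\ref{lem:steady}, then a box $B$ by Lemma~\ref{lem:box}, and then the set $\mathcal G$ for this box. Put $S_1=S\cap B$.

\medskip\noindent\emph{Step 1: small slacks are rare.}
For $\ell\in\mathcal L$ let $\tau_\ell$ be the smallest $\tau\in\{1,2,4,\dots\}$ for which $\theta a_\ell/\tau$ is steady on $B$, and put $v_\ell=\theta a_\ell/\tau_\ell\in\mathcal A$. Call $\ell$ \emph{tight} at $x$ if $\ell(x)\le\tau_\ell/2$. We claim that each $\ell$ is tight on at most a fraction $3\cdot4^{-h}$ of $S_1$.

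If $\tau_\ell=1$, then $\ell$ is tight nowhere on $S_1$. Otherwise let $x,x'$ be independent and uniform in $B$, and let $x^{(g)}$ arise from $x$ by replacing $x_g$ with $x_g'$. The $N$ events $\ell(x)-\ell(x^{(g)})>\tau_\ell/2$ are independent. By symmetry and the minimality of $\tau_\ell$, their probabilities sum to more than $\theta N/2$. So the probability that none occurs is at most $\exp(-\theta N/2)\le4^{-h}$. If the $g$-th event occurs and $\ell$ is tight at $x$, then $\ell(x^{(g)})<0$. The latter has probability at most $\varepsilon$, because $x^{(g)}$ is uniform in $B$ and $\ell$ is positive on $S_1$. Hence $\ell$ is tight on at most a fraction $4^{-h}+N\varepsilon=2\cdot4^{-h}$ of $B$. Passing from $B$ to $S_1$ adds at most $\varepsilon$, which proves the claim.

Call $x\in S_1$ \emph{good} if at most $12\cdot4^{-h}|\mathcal L|$ functions are tight at $x$. At least three quarters of $S_1$ are good.

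\medskip\noindent\emph{Step 2: a random restriction.}
Write $v_\ell=w_\ell+u_\ell+e_\ell$ as in~\eqref{eq:decomp}. Move all entries of $e_\ell$ of absolute value more than $L^{-2}$ into $u_\ell$. The supports of the $u_\ell$ still have size $\tO(1)$. Choose $p\ge L^{-O(1)}$ such that $p\,|\operatorname{supp}u_\ell|\le1/2$ for all $\ell$ and $256Np\le L^{-2}$. Let $U$ contain each element of $V$ independently with probability $p$. Call $x\in S_1$ \emph{balanced} if
\[
\Bigl|\sum_{j\in V}(e_\ell)_j\,x_j\,(\mathbf 1_{j\in U}-p)\Bigr|\le\frac\theta{16}\qquad\text{for all }\ell\in\mathcal L .
\]
The variance of this sum and the absolute value of each summand are at most $L^{-2}$. By Bernstein's inequality, a fixed $x$ is unbalanced with probability at most $2m\exp(-\Omega(L^2))\le1/16$. Moreover, for each $\ell$ we have $|U\cap\operatorname{supp}u_\ell|>h$ with probability at most $2^{-h}$. By the inequalities of Markov and Chebyshev, each of the following holds with probability at least $3/4$:
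\begin{itemize}
\item at least three quarters of $S_1$ are balanced;
\item $|U\cap\operatorname{supp}u_\ell|\le h$ for all but at most $4\cdot2^{-h}|\mathcal L|$ functions $\ell$;
\item $\pi(U)\ge p^2\pi(V)/2$.
\end{itemize}
Fix $U$ with all three properties. Let $S_2$ be the set of good balanced points, so that $|S_2|\ge|S_1|/2$. If $x,x'\in S_2$ agree outside $U$, the two sums above differ by $(1-p)\ip{e_\ell}{x-x'}$. Hence
\begin{equation}\label{eq:short}
|\ip{e_\ell}{x-x'}|\le\theta/4\qquad\text{for all }\ell\in\mathcal L.
\end{equation}

\medskip\noindent\emph{Step 3: fixing the integer forms.}
Divide $B$ into cells according to the coordinates outside $U$ and the inner products with the vectors in $\mathcal G$. There are at most $T=2^{|V\setminus U|}(2d^3+1)^{|\mathcal G|}$ cells. The cells in which $S_2$ has density below $2^{-\kappa-4}$ contain at most a quarter of $S_2$. So do the cells with fewer than $|S_2|/(4T)$ points of $S_2$. Take any other cell $A_3$ and put $S_3=S_2\cap A_3$. Then $(S_3,A_3)$ is a $(\kappa+4,K_2)$-piece with free coordinates $U$, where $K_2=\tO(K_1)$.

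\medskip\noindent\emph{Step 4: making all short patterns frequent.}
We subdivide the subcube of $S_3$ recursively. Let $F$ be a current subcube that meets $S_3$. Suppose that some assignment to a set $J$ of at most $h$ free coordinates occurs in less than a fraction $2^{-h-1}$ of $S_3\cap F$. Then subdivide $F$ according to the coordinates in $J$. Otherwise $F$ is final.

Follow a uniformly random point of $S_3$ through this process, and consider the quantity $\log(|F|/|S_3\cap F|)$. It is nonnegative and initially at most $K_2$. A subdivision decreases its expectation by $|J|$ minus the entropy of the coordinates in $J$. By Pinsker's inequality, this is at least $2^{-2h-1}$. So the expected number of subdivisions is at most $2^{2h+1}K_2$, and the expected final value is at most $K_2$. Consequently, each of the following has probability at most $1/4$:
\begin{itemize}
\item there are more than $2^{2h+3}K_2$ subdivisions;
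\item the final value exceeds $4K_2$;
\item the density of $S_3$ in $A_3\cap F$ is below $2^{-\kappa-6}$ for the final $F$.
\end{itemize}
Choose a final subcube $F$ for which none of these occurs, and let $V'$ be its set of free coordinates. Then $S'=S_3\cap F$ and $A'=A_3\cap F$ form a $(\kappa+6,4K_2)$-piece, and
\[
\pi(V')\ge p^2\pi(V)/2-h\,2^{2h+3}K_2 .
\]
If $C$ is large enough, then $4K_2\le K'$ and $\pi(V')\ge\pi(V)/L^C$.

\medskip\noindent\emph{Step 5: validity for $(S')^+$.}
All points of $S'$ are good. Hence at most $24\cdot2^{-h}|\mathcal L|$ functions are tight on a fraction $2^{-h-1}$ or more of $S'$. Discard these, and also the functions with $|U\cap\operatorname{supp}u_\ell|>h$. In total we discard at most $28\cdot2^{-h}|\mathcal L|\le2^{-\lambda}|\mathcal L|$ functions.

Let $\ell$ be any other function, and let $y=x_1+x_2-x_3\in(S')^+$. By Step~4, at least a fraction $2^{-h-1}$ of $S'$ agrees with $y$ on the support of $u_\ell$. So there is such a point $x\in S'$ at which $\ell$ is not tight. We have $\ip{u_\ell}{y-x}=0$. Since $y-x=(x_1-x_3)+(x_2-x)$, Step~3 gives $\ip{w_\ell}{y-x}=0$, and~\eqref{eq:short} gives $|\ip{e_\ell}{y-x}|\le\theta/2$. Therefore
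\[
\ell(y)=\ell(x)+\frac{\tau_\ell}\theta\ip{v_\ell}{y-x}\ \ge\ \ell(x)-\frac{\tau_\ell}2\ >\ 0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Put $\lambda=\lceil\sqrt{L\log L}\,\rceil$ and $R=\lfloor L/\lambda\rfloor+1$. Suppose that $q\ge\kappa\,2^{C'(\lambda+R\log L)}$ for a sufficiently large constant $C'$. Start with the $(\kappa,\kappa)$-piece $(S,\{0,1\}^d)$ and apply Lemma~\ref{lem:round} $R$ times. In each round, $\mathcal L$ consists of the functions that are negative somewhere on $S^+$ for the current set $S$. After $i$ rounds the parameters satisfy
\[
\kappa_i=\kappa+6i,\qquad K_i\le(2L^C)^i\,4^\lambda(\kappa+6R),\qquad\pi(V_i)\ge q/L^{Ci}.
\]
By the choice of $C'$, the hypothesis of the lemma holds in every round, and $\pi(V_R)>2K_R+4$.

A function that is nonnegative on $S^+$ remains so when $S$ shrinks. Since $m2^{-\lambda R}<1$, the last set $S_R$ satisfies $S_R^+\subseteq P$. Hence $S_R^+\subseteq\ORTH_q$, contradicting Lemma~\ref{lem:orth}. As $\lambda+R\log L=O(\sqrt{L\log L})$, the theorem follows.
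\end{proof}

\section{Lower Bounds}\label{sec:lower}

\subsection{Inner Products}

\begin{theorem}\label{thm:orth}
If $\ORTH_q$ has a formulation of size at most $m$ with $k$ additional variables, where $m\ge\max\{2q,4\}$, then $k+1\ge q\cdot2^{-O(\sqrt{\log m\log\log m})}$.
\end{theorem}
\begin{proof}
We may assume $k\le q$ and, after adding an unused variable if necessary, $k\ge1$. One of the sets $S$ given by Theorem~\ref{thm:remove} has at least $2^{2q-\kappa}$ elements, where $\kappa=O(k\log^2m)$. Its polyhedron $P$ is defined by at most $2m$ inequalities. Apply Theorem~\ref{thm:dense}; the factor $\log^2m$ is absorbed in the exponential term.
\end{proof}

To prove Theorem~\ref{thm:main} for a set $X$, it now suffices to put $q=\lfloor(n-4)/16\rfloor$ and to find an affine map $\chi$ that sends binary points to binary points and satisfies
\[
\chi(u,v)\in X\iff(u,v)\in\ORTH_q\qquad\text{for all }u,v\in\{0,1\}^q.
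\]
Substituting $\chi$ into a formulation of $X$ gives a formulation of $\ORTH_q$ of the same size and with the same additional variables.

\subsection{Tours and Connected Subgraphs}

Kaibel and Weltge encode a sum of bits by two tracks that cross or stay parallel. We use four tracks, and obtain products of bits from commutators, as in Barrington's theorem~\cite{Barrington}. Consider the permutations $\alpha(s,t)=(s+1,t)$ and $\beta(s,t)=(s,t+s)$ of $\F_2^2$. Applying $\alpha^{u_i},\beta^{v_i},\alpha^{u_i},\beta^{v_i}$ in this order sends $(s,t)$ to $(s,t+u_iv_i)$. Doing so for $i=1,\dots,q$ gives a sequence of $4q$ permutations whose composition is $(s,t)\mapsto(s,t+\ip uv)$.

Arrange $16q+4$ nodes in layers $0,\dots,4q$, each a copy of $\F_2^2$. Join layer $j-1$ to layer $j$ by four arcs according to the $j$-th permutation. Join the last layer to layer $0$ according to the fixed cycle
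\[
(0,0)\mapsto(0,1)\mapsto(1,0)\mapsto(1,1)\mapsto(0,0).
\]
Subdivide one of these four closing arcs by the remaining $n-16q-4$ nodes. Let $\chi(u,v)$ be the characteristic vector of the resulting arc set. The presence of each arc depends on at most one bit, so $\chi$ is affine.

If $\ip uv$ is even, the arcs form a hamiltonian cycle. If it is odd, one pass through all layers and back to layer $0$ exchanges $(0,0)$ with $(1,0)$ and fixes the other two nodes. The arcs then form three disjoint cycles. This proves Theorem~\ref{thm:main} for $\ATSP_n$. There are at least five layers, so no two arcs are antiparallel. Forgetting directions therefore proves the theorem for $\STSP_n$ and $\CONN_n$.

\subsection{Trees, Forests and Branchings}

Delete from this construction one fixed arc that is present for all $(u,v)$. If $\ip uv$ is even, we obtain a directed hamiltonian path. This is a spanning arborescence and a branching, and without directions it is a spanning tree and a forest. If $\ip uv$ is odd, two of the three cycles remain, so the arc set is none of these. This proves Theorem~\ref{thm:main} for $\ARB_n$, $\BRANCH_n$, $\SPT_n$ and $\FORESTS_n$, and completes its proof.

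\section{Open Questions}\label{sec:open}

Theorem~\ref{thm:main} and Proposition~\ref{prop:upper} determine the exponent of the number of additional variables, but not its exact order. Also, our bound becomes trivial when $\log m$ is of order $\log^2n/\log\log n$. Both limitations come from iterating Lemma~\ref{lem:round}; the loss in Theorem~\ref{thm:remove} is only polylogarithmic. We leave the following questions open.
\begin{enumerate}
\item Does every polynomial size formulation of $\STSP_n$ have $\Omega(n/\log n)$ additional variables?
\item Does the bound $k\ge n^{1-o(1)}$ hold for all formulations of size $2^{n^{o(1)}}$?
\item How many additional variables are needed for $T$-joins and for the vertices of the permutahedron, two further sets with exponential relaxation complexity~\cite{KW}?
\end{enumerate}

\end{document}
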